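\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathsf T}
\newcommand{\Ent}{\mathsf H}
\newcommand{\I}{\mathsf I}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
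\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Geodesic planes in covers]{Classification of geodesic plane closures in covers of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the orbit closure theorem of Ratner and Shah for $\SO_0(k,1)$, $k\ge2$, on every regular cover of a closed hyperbolic $n$-manifold whose deck group has subexponential growth, and in particular on every $\Z^d$-cover. The proof rests on an entropy estimate which shows that a plane fills, at exponentially small scales, the closed totally geodesic submanifold that it follows. As a corollary, in every dimension and codimension, a dense geodesic plane in the closed manifold lifts to a dense plane in the cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By theorems of Ratner \cite{Ratner} and Shah \cite{Shah1}, the closure of a geodesic plane in a closed hyperbolic manifold is a totally geodesic submanifold. In infinite volume, results of this kind are known for some geometrically finite manifolds: acylindrical $3$-manifolds \cite{MMO1,MMO2,BO} and manifolds with Fuchsian ends \cite{LO}. There the geometry of the convex core forces unipotent orbits to return often to a compact set. Geometrically infinite manifolds offer no such recurrence, and the closest result we know is Mj's description of minimal invariant sets in degenerate $3$-manifolds \cite{Mj}.

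The simplest geometrically infinite manifolds are the $\Z$-covers of closed ones. Farre, Landesberg and Minsky \cite{FLM1,FLM2} classified horocycle orbit closures in $\Z$-covers of closed surfaces. They found that Ratner's theorem fails there: a non-dense horocycle has a fractal closure, governed by the geodesics that leave the cover at top speed. They point to higher dimensions and higher rank abelian covers as the next settings to study. In higher dimensions there are more subgroups generated by unipotents, and one wants to know for which of them Ratner's theorem survives.

In this paper we show that it survives for all of those that are not themselves unipotent. The classification has the following features.

\begin{itemize}
\item \emph{Homogeneity:} every orbit closure of $\SO_0(k,1)$ in the frame bundle of the cover is a single orbit of a connected subgroup.
\item \emph{Density lifts:} the closure of a plane upstairs has the same dimension as the closure of its projection downstairs.
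\item \emph{One horocycle flow is enough:} the same holds for the group generated by the geodesic flow and a single horocycle flow.
\item \emph{Generality:} the dimension and codimension are arbitrary, the closed manifold need not be arithmetic, and the cover may be transient.
\end{itemize}

\subsection{Main results}
Let $G=\SO_0(n,1)$ and let $M_0=\Gamma_0\backslash\bH^n$ be a closed oriented hyperbolic manifold. Let $\Gamma\lhd\Gamma_0$ be such that $\Gamma_0/\Gamma$ has subexponential growth; for example, $\Gamma_0/\Gamma$ may be abelian or nilpotent. The cover $M=\Gamma\backslash\bH^n$ has frame bundle $\Gamma\backslash G$. Let $A$ be the frame flow and $N$ the expanding horospherical subgroup. For $2\le k\le n$ put
\[H_k=\SO_0(k,1),\qquad B_k=(N\cap H_k)A .\]
Orbits of $H_k$ project to geodesic $k$-planes.

\begin{theorem}\label{thm:main}
For every $2\le k\le n$ and every $x\in\Gamma\backslash G$ there is a closed connected subgroup $H_k\le L\le G$ such that
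\[\overline{xB_k}=\overline{xH_k}=xL .\]
The group $L$ is conjugate to $H_m\times C'$, where $C'\le\SO(n-m)$ is compact and $m$ is the dimension of the closure in $M_0$ of the $k$-plane determined by $x$.
\end{theorem}

\begin{corollary}\label{cor:planes}
The closure of a geodesic plane of dimension $k\ge2$ in $M$ is a properly immersed totally geodesic submanifold. The plane is dense in $M$ if and only if its projection is dense in $M_0$.
\end{corollary}

A $\Z$-cover carries a continuous equivariant height function $\tau:M\to\R$. On each non-dense horocycle in \cite{FLM2}, $\tau$ is bounded on exactly one side. Planes never behave in this way.

\begin{corollary}\label{cor:height}
In a $\Z$-cover, a geodesic plane of dimension $k\ge2$ either lies in a compact totally geodesic submanifold or is mapped onto $\R$ by $\tau$.
\end{corollary}

\begin{remarks*}\mbox{}
\begin{enumerate}[leftmargin=*]
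\item The factor $A$ cannot be removed from $B_k$, by \cite{FLM2}. We do not classify orbit closures of unipotent subgroups.
\item The second statement of Corollary \ref{cor:planes} needs some hypothesis on the deck group, as the universal cover shows. Our proof does not treat amenable groups of exponential growth, or manifolds with cusps.
\end{enumerate}
\end{remarks*}

\subsection{About the proof}
Equidistribution in $M_0$ shows that a typical ray in a dense plane drifts a distance $o(T)$ in time $T$ in a $\Z$-cover. This leaves open that every ray in the plane drifts slowly out of the same end. To bring the plane back we need to know how it is distributed at a scale $e^{-\rho}$, with $\rho$ much larger than the drift.

\subsection*{Entropy and traps}
We push a horocycle arc by the geodesic flow for a time of order $T$, and measure its entropy rate $h$ at scales $e^{-\rho}$ with $\rho=o(T)$. The central result is Theorem \ref{thm:entropy}: either $h\ge m-1$, or the plane is exponentially close to a closed totally geodesic submanifold of dimension less than $m$ and volume $e^{o(T)}$. Low entropy first confines the arc to a short list of subspaces, which we call a \emph{trap}. A closing lemma makes the trap algebraic, and the superrigidity theorem of Bader, Fisher, Miller and Stover \cite{BFMS} (see also \cite{MM}) shows that $M_0$ is then arithmetic.

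\subsection*{Returns}
A dense plane may follow one closed submanifold after another at all times, so we cannot simply wait until $h=n-1$. We work instead in the cover of the submanifold being followed. There full entropy forces sublinear drift, and a projection argument brings the plane back near any given vector. In the limit, the closure contains a plane of larger dimension, and we conclude by induction.

The scheme of closing lemma, high dimension and a final $L^2$ estimate comes from effective homogeneous dynamics \cite{EMV,LM}. The closest work is \cite{LMY}, which outlines how to handle intermediate subgroups for arithmetic quotients of products of $\mathrm{SL}_2$, using a Bourgain-type projection theorem. We need no rate, and we argue with Shannon entropy instead. The comparison of stable and unstable entropy is modeled on \cite{MT}, and the passage from small entropy growth to subspaces is in the spirit of \cite{Hochman}.

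\subsection{Organization of the paper}
After the preliminaries in \S\ref{sec:prelim}, \S\S\ref{sec:entropy}--\ref{sec:traps} take place in $M_0$ and prove Theorem \ref{thm:entropy}. The cover enters in \S\ref{sec:returns}. The main results are deduced in \S\ref{sec:structure}.

\section{Preliminaries}\label{sec:prelim}

Until \S\ref{sec:structure} we assume $n\ge3$. By local rigidity we may conjugate $\Gamma_0$ so that its matrix entries lie in a number field \cite{Rag}.

\subsection{Frames and subspaces}
Let $e_0,\dots,e_n$ be the standard basis of $\R^{n,1}$, with $o=e_0\in\bH^n$. A frame $g\in G$ lies over the unit vector $ge_1$ at $go$, whose forward and backward endpoints are the null lines of $g(e_0\pm e_1)$. Thus $a_t(e_0\pm e_1)=e^{\pm t}(e_0\pm e_1)$. For $z\in\R^{n-1}=\langle e_2,\dots,e_n\rangle$, the element $n(z)\in N$ fixes $e_0-e_1$ and satisfies
\begin{equation}\label{eq:n}
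n(z)(e_0+e_1)=e_0+e_1+2z+|z|^2(e_0-e_1),\qquad n(z)a_t=a_tn(e^tz).
\end{equation}
The opposite group is $N^-=\{n^-(w)\}$. Let $P_k=\langle e_0,\dots,e_k\rangle$, so that $H_k=\SO_0(P_k)$. We write $H=H_2$, $u_s=n(se_2)$, $U=\{u_s\}$, $U^-=N^-\cap H$, and $C=\SO(n-2)$ for the pointwise stabilizer of $P_2$.

A subspace $W\subset\R^{n,1}$ is \emph{Lorentzian} if $\bH_W=W\cap\bH^n$ is non-empty; we then put $G_W=\SO_0(W)$. Let $\dist_k(g,W)$ be the Hilbert--Schmidt norm of the map $P_k\to W^\perp$ given by $g$ followed by Lorentz-orthogonal projection, and let $\dist=\dist_2$. This is unchanged when $g$ and $W$ are translated together. For $b\in H$ and $t\ge0$,
\begin{equation}\label{eq:dist}
\dist(gb,W)\le\|b\|\dist(g,W),\qquad \max_{0\le s\le1}\dist(gu_sa_t,W)\ge c\,e^t\dist(g,W).
\end{equation}
The second inequality holds because the vectors $u_s(e_0+e_1)$ span $P_2$.

Let $\K$ be the set of frames over a bounded fundamental domain for $\Gamma_0$. Distances between subspaces are measured by Euclidean angles. If $g\in\K$ and $gP_2$ lies within a small angle $\ep$ of a subspace $S$, then $S$ is Lorentzian and $\dist(g,S)=O(\ep)$, and conversely.

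We will use two elementary facts. First, translation lengths in $\Gamma_0$ are bounded below, so
\begin{equation}\label{eq:axis}
[p,\gamma p]\text{ passes within }O(1)\text{ of the axis of }\gamma\qquad(p\in\bH^n,\ 1\ne\gamma\in\Gamma_0).
\end{equation}
Second, Remez's inequality: a polynomial $f\neq0$ of degree $d$ satisfies $|f|\le\ep\sup_I|f|$ on a proportion $O(\ep^{1/d})$ of any interval $I$.

\subsection{Closed and special subspaces}
Fix a ball $B_0\subset\bH^n$ containing the $2$-neighborhood of $\K o$.

\begin{definition}
A Lorentzian subspace $W$ of dimension at least $3$ is \emph{closed} if only finitely many of its $\Gamma_0$-translates meet $B_0$. Its \emph{complexity} $\cx(W)$ is the logarithm of their number. A subspace is \emph{generic} if it lies in no proper closed subspace.

A subspace $W$ is \emph{$\theta$-special at $g$} if it is spanned by fixed points at infinity of non-trivial elements of $\Gamma_0$ that preserve $W$ and move $go$ by at most $\theta$.
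\end{definition}

If $W$ is closed then $\Stab_{\Gamma_0}(W)\backslash\bH_W$ is compact, of volume $O(e^{\cx(W)})$. The whole space is closed, and so is the intersection of two closed subspaces that contain a common geodesic plane. For $\theta\ge1$, at most $e^{O(\theta)}$ subspaces are $\theta$-special at frames of $\K$.

\begin{lemma}\label{lem:liouville}
Let $W,W'$ be spanned by fixed points of non-trivial elements of $\Gamma_0$ moving $o$ by at most $\theta\ge1$. Then $W$ has a basis of unit vectors representing such fixed points whose least singular value is at least $e^{-O(\theta)}$. Each principal angle between $W$ and $W'$ is either $0$ or at least $e^{-O(\theta)}$.
\end{lemma}

\begin{proof}
These elements are words of length $O(\theta)$ in fixed generators. So their fixed points, and hence the singular values and the sines of the principal angles, are algebraic of bounded degree and logarithmic height $O(\theta)$. Apply Liouville's inequality.
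\end{proof}

\begin{lemma}\label{lem:closedspecial}
A closed subspace $W$ meeting $B_0$ is $O(1+\cx W)$-special at every frame of $\K$.
\end{lemma}

\begin{proof}
Let $r$ be a large multiple of $1+\cx W$. Take a ray in $\bH_W$ from a point of $B_0$, and the ball of radius $r$ in $\bH_W$ centered at distance $3r$ along it. By volume, this ball contains $p$ and $\gamma p$ for some $1\ne\gamma\in\Stab_{\Gamma_0}(W)$. By \eqref{eq:axis}, a fixed point of $\gamma$ is within $O(e^{-2r})$ of the endpoint of the ray. Apply this to $\dim W$ rays in general position.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $W\subset W'$ be closed and let $\Lambda=\Stab_\Gamma(W)\cap\Stab_\Gamma(W')$. Balls of radius $R$ in $\Lambda\backslash\bH_W$ have volume at most $e^{\cx W+\cx W'}\phi(R)$, where $\phi$ is a subexponential function depending only on $M\to M_0$.
\end{lemma}

\begin{proof}
Such a ball is covered by images of non-empty sets $\bH_W\cap\gamma B_0$, with $\gamma\in\Gamma_0$ in subexponentially many cosets of $\Gamma$. If $\Gamma\gamma=\Gamma\gamma'$ and $\gamma^{-1}(W,W')=\gamma'^{-1}(W,W')$, then $\gamma'\gamma^{-1}\in\Lambda$ and the two images agree. There are at most $e^{\cx W+\cx W'}$ possibilities for $\gamma^{-1}(W,W')$.
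\end{proof}

\subsection{Equidistribution and superrigidity}

\begin{theorem}[Ratner \cite{Ratner}, Shah \cite{Shah1,Shah2}]\label{thm:shah}
If $xP_2$ is generic, then $xH$ is dense in $\Gamma_0\backslash G$, and the arcs $\{xu_sa_t:0\le s\le1\}$ equidistribute to Haar measure as $t\to\infty$.
\end{theorem}

Let $\ell$ be the adjoint trace field of $\Gamma_0$, a number field, and let $\mathbf G$ be the adjoint $\ell$-form of $G$ with $\Ad\Gamma_0\subset\mathbf G(\ell)$.

\begin{theorem}[Bader--Fisher--Miller--Stover]\label{thm:bfms}
If $\Gamma_0$ is not arithmetic, there is a completion $\ell_v$ of $\ell$ with the following property. For every faithful irreducible $\ell_v$-rational representation $V$ of $\mathbf G$, the space $\Gamma_0\backslash(G\times\mathbb P(V))$ carries no $H$-invariant measure projecting to Haar measure on $\Gamma_0\backslash G$.
\end{theorem}

This is \cite[Theorem 1.6]{BFMS}, applied at a place where $\Gamma_0$ is unbounded and its representation does not extend to $G$. Such a place exists by \cite[\S3.2]{BFMS}, and the compatibility hypothesis is verified in \cite[\S3.4]{BFMS}.

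\subsection{Terminology for asymptotics and entropy}
Most objects below depend on an index $j\to\infty$, which we suppress. Limits are taken along a fixed non-principal ultrafilter, and statements need only hold for almost all $j$. Implied constants and constants $c>0$ do not depend on $j$. We write $r\prec r'$ for $r=o(r')$. \emph{With high probability} means with probability tending to $1$.

Shannon entropy and mutual information are denoted by $\Ent$ and $\I$. We write $X\asymp Y$ if each value of either random variable is compatible with $O(1)$ values of the other. Replacing $X$ by $Y$ then changes entropies by $O(1)$. For $\rho\to\infty$ we use the following standard facts.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $X$ takes $e^{O(\rho)}$ values, changing its law by $o(1)$ in total variation changes $\Ent(X)$ by $o(\rho)$.
\item\label{E2} Suppose $X$ takes $O(e^{d\rho})$ values given $Y$, and $\Ent(X|Y)\ge d\rho-o(\rho)$. Then with high probability $X$ avoids any set of $O(e^{(d-c)\rho})$ values determined by $Y$.
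\end{enumerate}

\section{Entropy of expanding arcs}\label{sec:entropy}

In \S\S\ref{sec:entropy}--\ref{sec:returns} we fix $x\in\K$ with $xP_2$ generic, a sequence $T\to\infty$, and constants $0<\sigma_1<\sigma_2$. We call $[\sigma_1,\sigma_2]$ the \emph{window}. Consider the random frame
\[y=xu_sa_t,\qquad (s,t)\text{ uniform in }[0,1]\times[\sigma_1T,\sigma_2T],\]
and let $g$ be its $\Gamma_0$-translate in $\K$. By \eqref{eq:n},
\begin{equation}\label{eq:inv}
\text{the laws of }y\text{ and }yu_ra_{r'}\text{ differ by }o(1)\qquad(r=O(1),\ r'=o(T))
\end{equation}
in total variation.

\subsection{Boxes}
As an $H\times C$-module, $\mathfrak g=\mathfrak r\oplus\mathfrak c$ with $\mathfrak r\cong\mathfrak h\otimes\R^{n-1}$. We can therefore write $\zeta\in\mathfrak r$ as $(\zeta_-,\zeta_0,\zeta_+)\in(\R^{n-1})^3$ so that
\[\Ad(a_{-t})\zeta=(e^{-t}\zeta_-,\zeta_0,e^t\zeta_+),\quad
\Ad(u_{-1})\zeta=(\zeta_-,\zeta_0+\zeta_-,\zeta_++\zeta_0+\tfrac12\zeta_-).\]
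The groups $U^-$ and $U$ are tangent to $(\mathbf e,0,0)$ and $(0,0,\mathbf e)$ for a unit vector $\mathbf e$. An element of $C$ acts on all three coordinates by one rotation fixing $\mathbf e$.

Fix a small $\ep_0>0$. For $\mathbf r=(r_-,r_0,r_+)$ with $r_\pm\ge0$ and $0\le r_0\le r_-+r_+$, let
\[\mathcal B(\mathbf r)=\exp\{\zeta\in\mathfrak r:|\zeta_i|\le\ep_0e^{-r_i}\}\cdot C.\]
The condition on $r_0$ makes the coordinate box closed under brackets, up to a constant and modulo $\mathfrak c$. By the Campbell--Hausdorff formula, a product of boundedly many copies of $\mathcal B(\mathbf r)$ lies in a bounded dilate of it. So $\Gamma_0\backslash G/C$ has a partition in which each cell lies in a translate of $\mathcal B(\mathbf r)$ and each translate meets $O(1)$ cells. Let $y[\mathbf r]$ be the cell of $y$, and put $F(\mathbf r)=\Ent(y[\mathbf r])$. Conjugating and intersecting boxes gives
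\begin{equation}\label{eq:boxes}
(ya_t)[r_-+t,r_0,r_+-t]\asymp y[\mathbf r],\qquad (y[\mathbf r],y[\mathbf r'])\asymp y[\max(\mathbf r,\mathbf r')].
\end{equation}
By volume, raising a parameter by $t$ changes $F$ by $O(t+1)$.

\begin{lemma}\label{lem:rate}
There are $h\ge0$ and $1\prec\rho_0\prec T$ such that $F(0,0,\rho)=h\rho+o(\rho)$ whenever $\rho_0\prec\rho\prec T$.
\end{lemma}

\begin{proof}
Put $h(\ep)=\lim F(0,0,\ep T)/\ep T$. By \eqref{eq:boxes},
\[y[0,0,r+r']\asymp\big(y[0,0,r],(ya_r)[0,0,r']\big).\]
For $r\le\ep T$ the laws of $y$ and $ya_r$ differ by $O(\ep)$. Cutting $[0,\ep T]$ into pieces of length $\ep'T$ gives $h(\ep)\le(1+\ep'/\ep)(h(\ep')+O(\ep))$. Hence $h=\lim_{\ep\to0}h(\ep)$ exists. Since $F$ is coarsely Lipschitz, $F(0,0,\ep T)/T\to\ep h(\ep)$ uniformly in $\ep\in(0,1]$, with error at most $\eta\to0$, say. Take $\rho_0=\sqrt\eta\,T+\sqrt T$.
\end{proof}

We call $h$ the \emph{entropy of the window}. A sequence $\rho$ with $\rho_0\prec\rho\prec T$ is a \emph{scale}. Any sequence that is $o(T)$ is $o(\rho)$ for some scale $\rho$. If $\rho$ is a scale, any sequence that is $o(\rho)$ is $o(\rho')$ for some scale $\rho'\prec\rho$.

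\subsection{Independence}
Given a scale $\rho$, put $Q=y[\rho,\rho,\rho]$ and choose a frame $q$ in each cell. Write $y\in q\exp(\zeta)C$ modulo $\Gamma_0$, and let $X_-,X_0,X_+$ be the coordinates of $\zeta$ rounded to precision $e^{-2\rho}$. A bar denotes reduction modulo $\R\mathbf e$, rounded in the same way. Multiplication inside a cell is additive up to $O(e^{-2\rho})$. So adjoining some of the $X_i$ to $Q$ amounts, up to $\asymp$, to doubling the corresponding parameters.

\begin{lemma}\label{lem:indep}
Let $\rho$ be a scale.
\begin{enumerate}[label=(\alph*)]
\item There is a function $\kappa$ with $\kappa(0)=0$ and $\kappa(\beta)\ge h\beta$ such that
\[F(\alpha\rho,\beta\rho,\alpha'\rho)=\big(h(\alpha+\alpha')+\kappa(\beta)\big)\rho+o(\rho)\]
for all fixed $\alpha,\alpha'\ge0$ and $0\le\beta\le\alpha+\alpha'$.
\item $\Ent(X_-\mid Q,X_0,X_+,\bar X_-)\ge\rho-o(\rho)$.
\end{enumerate}
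\end{lemma}

\begin{proof}
By \eqref{eq:inv}, \eqref{eq:boxes} and \ref{E1}, the limit of $F(\alpha\rho,\beta\rho,\alpha'\rho)/\rho$ has the form $f(\alpha+\alpha',\beta)$, and $f(\alpha,0)=h\alpha$. The increment $f(\alpha+\ep,\beta)-f(\alpha,\beta)$ is the normalized conditional entropy of raising $r_+$ by $\ep\rho$. Conditioning decreases entropy, so by \eqref{eq:boxes} this increment is non-increasing in both $\alpha$ and $\beta$. Monotonicity in $\beta$ shows that it is at most $h\ep$. It is also at least $h\ep$, because it is non-increasing in $\alpha$ and $f(\alpha,\beta)\ge h\alpha$ for all $\alpha\geq\beta$. This gives the formula in (a), with $\kappa\ge0$. In particular
\begin{equation}\label{eq:Xminus}
\Ent(X_-|Q,X_0)=h\rho+o(\rho),\qquad \Ent(X_-|Q,X_0,X_+)=h\rho+o(\rho).
\end{equation}

The cell of $yu_1$ is $\asymp Q$. Given both cells, the coordinates of $yu_1$ are those of $\Ad(u_{-1})\zeta$, up to a known translation, a known element of $C$, and $O(e^{-2\rho})$. So by \eqref{eq:inv},
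\[\Ent(X_0|Q)=\Ent(X_0+X_-|Q)+o(\rho)\ge\Ent(X_-|Q,X_0)-o(\rho).\]
That is, $\kappa(2)-\kappa(1)\ge h$. The same argument at the scale $\beta\rho$ gives $\kappa(2\beta)-\kappa(\beta)\ge h\beta$. Summing over $\beta/2,\beta/4,\dots$ completes (a).

For (b), replace $y$ by $yu_r$ with $r$ independent and uniform in $[0,e^{-\rho}]$. Given $y$, the new pair $(Q,\bar X_+)$ takes $O(1)$ values, while the new pair $(Q,X_+)$ has entropy $\rho-O(1)$. Hence $\Ent(X_+|Q,\bar X_+)\ge\rho-o(\rho)$, and so $\Ent(\bar X_+|Q)\le(h-1)\rho+o(\rho)$. Applying $u_1$ as before,
\[\Ent(\bar X_-|Q,X_0,X_+)\le\Ent(\bar X_++\bar X_0+\tfrac12\bar X_-\mid Q)+O(1)\le(h-1)\rho+o(\rho).\]
Subtract this from the second equation of \eqref{eq:Xminus}.
\end{proof}

\subsection{Lines}\label{ss:lines}
Cover $\K/C$ by finitely many charts
\[g=g_0\,n^-(w)\,n(z)\,b,\qquad |w|,|z|\le1,\]
where $b$ is near the identity in the centralizer of $A$, and assign each frame to one chart. Define $v\in\R^{n-1}$ by $bu_sb^{-1}=n(sv)$. Then $\frac12\le|v|\le2$, $v$ determines $b$ modulo $C$, and
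\begin{equation}\label{eq:line}
gu_s=g_0\,n^-(w)\,n(z+sv)\,b.
\end{equation}
So $w$ is the backward endpoint, and when it is placed at infinity the plane becomes the line through the forward endpoint $z$ in the direction $v$.

Let $\rho$ be a scale and $\delta=e^{-\rho}$. Round $w,v,z$ to precision $\delta$. Let $\omega$ consist of the chart and $w$, and let $\xi$ be the forward endpoint of $g$ to precision $\delta$. Then
\begin{gather*}
\omega\asymp y[\rho,0,0],\qquad \xi\asymp y[0,0,\rho],\qquad(\omega,z)\asymp(\omega,\xi)\asymp y[\rho,0,\rho],\\
(\omega,v)\asymp y[\rho,\rho,0],\qquad(\omega,v,z)\asymp y[\rho,\rho,\rho].
\end{gather*}
Lemma \ref{lem:indep}(a) therefore gives, up to errors $o(\rho)$,
\begin{equation}\label{eq:chart}
\Ent(\xi)=\Ent(z|\omega)=h\rho,\qquad \I(\xi;\omega)=0,\qquad \Ent(v|\omega)=\Ent(v|\omega,z)\ge h\rho .
\end{equation}
Let $\lambda=\lambda(v,z)$ consist of $v$ and the rounded projection of $z$ to $v^\perp$. Replace $y$ by $yu_r$ with $r$ independent and uniform in $[0,1]$. By \eqref{eq:line}, the new pair $(\omega,\lambda)$ takes $O(1)$ values given $y$. As in the last proof,
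\begin{equation}\label{eq:along}
\Ent(z|\omega,\lambda)\ge\rho-o(\rho).
\end{equation}

\begin{definition}
A \emph{trap of dimension $d$} consists of a scale $\rho$ and a non-random list $\cL$ of $e^{o(\rho)}$ Lorentzian subspaces of dimension $d$ such that, with probability bounded below, $\dist(g,S)\le e^{-\rho}$ for some $S\in\cL$.
\end{definition}

\begin{prop}\label{prop:trap}
If $h<m-1$, where $2\le m\le n$, then there is a trap of dimension $m$.
\end{prop}

\begin{proof}
The idea is to walk along lines. The walk sweeps out an ellipsoid, and by \eqref{eq:chart} this ellipsoid accounts for all the entropy of $z$.

Fix a large integer $p$. Given $\omega$, define a Markov chain starting at $z_0=z$. Draw $v_i$ from the law of $v$ given $z=z_{i-1}$, and then draw $z_i$ from the law of $z$ given $\lambda=\lambda(v_i,z_{i-1})$. Given $\omega$, each $z_i$ has the law of $z$ and each $v_i$ has the law of $v$. Also
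\[z_i-z_{i-1}=s_iv_i+O(\delta),\qquad s_i=O(1).\]
Write $\bv=(v_1,\dots,v_p)$. By the Markov property, $\Ent(\bv|\omega,z_0)\ge p\,\Ent(v|\omega,z)$, and the entropy of the whole chain given $(\omega,z_0)$ is $p\,\Ent(v|\omega,z)+p\,\Ent(z|\omega,\lambda)$. On the other hand $\Ent(\bv|\omega)\le p\,\Ent(v|\omega)$. So \eqref{eq:chart} and \eqref{eq:along} give
\begin{equation}\label{eq:chain}
\I(z_0;\bv|\omega)=o(\rho),\qquad \Ent(z_1,\dots,z_p\mid\omega,z_0,\bv)\ge p\rho-o(\rho).
\end{equation}

Let $E_i$ be the image of the unit ball under $(\delta^2I+\sum_{l\le i}v_lv_l^{\mathsf t})^{1/2}$, and let $N_i=\vol E_i/\vol E_0$. This is comparable to the $\delta$-covering number of $E_i$. Tile $\R^{n-1}$ by translates of the box with the same axes as $E_p$, and let $\pi$ be the tile containing $z_0$.

\begin{claim}\label{clm:tile}
$\E\log N_p\le h\rho+o(\rho)$ and $\Ent(\pi|\omega,\bv)\le n^2\rho/p+o(\rho)$.
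\end{claim}

\begin{proof}[Proof of the claim]
Given $z_0$, $z_p$ and $\bv$, the sum $\sum s_iv_i$ is known up to $O(\delta)$. By the singular value decomposition, this confines $(s_1,\dots,s_p)$ to $O(\delta^{-p}/N_p)$ cubes of side $\delta$. So \eqref{eq:chain} gives $\Ent(z_p|\omega,z_0,\bv)\ge\E\log N_p-o(\rho)$. Since $z_p-z_0$ lies in a bounded multiple of $E_p$, the pair $(\bv,z_p)$ determines $\pi$ up to $O(1)$ choices. Therefore
\begin{equation}\label{eq:tile}
\begin{split}
h\rho+o(\rho)\ge\Ent(z_p|\omega,\bv)&\ge\Ent(\pi|\omega,\bv)+\Ent(z_p|\omega,z_0,\bv)-O(1)\\
&\ge\Ent(\pi|\omega,\bv)+\E\log N_p-o(\rho).
\end{split}
\end{equation}
This gives the first assertion.

The numbers $\log N_i$ increase from $0$ to at most $(n-1)\rho+O(1)$. So for some $i<p$ we have $\E\log(N_{i+1}/N_i)\le n\rho/p$. By the matrix determinant lemma, $v_{i+1}\in(N_{i+1}/N_i)E_i$, and this set is covered by $O((N_{i+1}/N_i)^{n-1}N_i)$ cubes of side $\delta$. Recording $\lceil\log(N_{i+1}/N_i)\rceil$ costs entropy $O(\log\rho)$. Hence
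\[h\rho-o(\rho)\le\Ent(v|\omega,z)\le\Ent(v_{i+1}|\omega,v_1,\dots,v_i)\le\E\log N_p+n^2\rho/p+o(\rho).\]
Insert this in \eqref{eq:tile}.
\end{proof}

Choose $c\in(0,1)$ with $h<(1-c)^2(m-1)$. If $m-1$ semi-axes of $E_p$ exceed $\delta^c$, then $\log N_p\ge(1-c)(m-1)\rho$. By the claim, the complementary event $\mathcal E$ has probability at least $c$. On $\mathcal E$ the tile $\pi$ is within $O(\delta^c)$ of an affine subspace of dimension $m-2$. By \eqref{eq:n}, the forward endpoint is then within $\delta^{c/2}$ of an $m$-dimensional subspace $S(\Sigma)\subset\R^{n,1}$ determined by $\Sigma=(\omega,\bv,\pi)$. Moreover
\[\I(\xi;\Sigma)\le\I(\xi;\omega)+\I(z_0;\bv|\omega)+\Ent(\pi|\omega,\bv)\le n^2\rho/p+o(\rho).\]

We obtain a list by Shannon's random covering argument. Let
\[\iota=\log\frac{\mathbb P(\xi,\Sigma)}{\mathbb P(\xi)\mathbb P(\Sigma)}.\]
Its mean is $\I(\xi;\Sigma)$ and its negative part has mean at most $1$. So for large $p$, the event $\mathcal E'=\mathcal E\cap\{\iota\le\rho/\sqrt p\}$ has probability at least $c/2$. With probability at least $c/4$, the value of $\xi$ satisfies $\mathbb P(\mathcal E'|\xi)\ge c/4$. Such a $\xi$ is within $O(\delta^{c/2})$ of $S(\Sigma')$, for an independent copy $\Sigma'$ of $\Sigma$, with probability at least $\frac c4e^{-\rho/\sqrt p}$. Take $\lceil e^{2\rho/\sqrt p}\rceil$ independent copies, and then let $p\to\infty$ slowly. We get a non-random list of $e^{o(\rho)}$ subspaces of dimension $m$ such that, with probability at least $c/5$, the vector $g(e_0+e_1)$ is within $O(\delta^{c/2})$ of one of them.

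Enlarge the list by the finitely many $\gamma\in\Gamma_0$ for which $\gamma\K$ meets $\K u_{[0,1]}$. By \eqref{eq:inv}, with probability bounded below, the vector $gu_s(e_0+e_1)$ is $O(\delta^{c/2})$-close to the list for a set of $s\in[0,1]$ of measure bounded below. A single member $S$ then serves a set of $s$ of measure $e^{-o(\rho)}$. The vector is a quadratic polynomial in $s$ whose coefficients span $gP_2$, so Remez's inequality gives $\dist(g,S)\le\delta^{c/3}$. This is a trap at the scale $c\rho/3$.
\end{proof}

\section{Traps and closed submanifolds}\label{sec:traps}

In this section we identify the obstruction to large entropy.

\begin{theorem}\label{thm:entropy}
Suppose the window $[\sigma_1,\sigma_2]$ has entropy $h<m-1$, where $2\le m\le n$. Then $\Gamma_0$ is arithmetic, and there are closed subspaces $W$ with
\[\dim W\le m,\qquad \cx(W)=o(T),\qquad \dist(x,W)\le e^{-\sigma_1T}.\]
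\end{theorem}

We assume $h<m-1$ throughout the section. Let $d_0$ be the least dimension of a trap. By Proposition \ref{prop:trap}, $3\le d_0\le m$.

\begin{lemma}\label{lem:unique}
Let $\rho$ be a scale and $\cL$ a list of $e^{o(\rho)}$ Lorentzian subspaces of dimension $d_0$. With high probability, all $S\in\cL$ with $\dist(g,S)\le e^{-\rho}$ are within $e^{-\rho/2}$ of each other.
\end{lemma}

\begin{proof}
For $S,S'\in\cL$ at distance more than $e^{-\rho/2}$, let $S\wedge S'\subsetneq S$ be spanned by the principal vectors of $S$ whose angle with $S'$ is at most $e^{-\rho/2}$. If $gP_2$ is within $O(e^{-\rho})$ of both $S$ and $S'$, it is within $O(e^{-\rho/2})$ of $S\wedge S'$. There are $e^{o(\rho)}$ such subspaces, all of dimension less than $d_0$. So this event has probability $o(1)$.
\end{proof}

\subsection{A closing lemma}

\begin{lemma}\label{lem:closing}
There are scales $\theta\prec D$ such that, with probability bounded below, some subspace $W$ of dimension $d_0$ is $\theta$-special at $g$ and has $\dist(g,W)\le e^{-D}$.
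\end{lemma}

\begin{proof}
Let $(\rho,\cL)$ be a trap of dimension $d_0$, of probability at least $c$. Fix an integer $K\ge4(n+3)/c$ and scales $t_i$ with
\[\log|\cL|\prec t_1\prec\dots\prec t_K\prec\rho.\]
For $s\in[0,1]$ write $gu_sa_{t_i}=\gamma g'$, with $\gamma\in\Gamma_0$ and $g'\in\K$. Say that $s$ is \emph{caught at time $t_i$ by} $S\in\cL$ if $\dist(g',S)\le e^{-\rho}$. Call $i$ \emph{good} if the caught $s$ have measure at least $c/4$. By \eqref{eq:inv}, with probability at least $c/4$ there are at least $cK/4\ge n+3$ good indices.

If $s$ is caught, then $\dist(g,\gamma S)\le e^{-2\rho/3}$ by \eqref{eq:dist}. The subspaces $\gamma S$ belong to a non-random list of size $e^{o(\rho)}$. By Lemma \ref{lem:unique} we may assume that, for the given $g$, they all lie within $e^{-\rho/3}$ of one of them, $S_g$.

Let $\Delta_i$ be the set of $1\ne\eta\in\Gamma_0$ such that $d(o,\eta o)\le3t_i$ and $\eta S_g$ is within $e^{-\rho/(4i)}$ of $S_g$. Let $W_i$ be the span of their fixed points. Both $\Delta_i$ and $W_i$ increase with $i$.

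\begin{claim}
$\dim W_i\le d_0$ for all $i$, and $\dist(g,W_i)=O(e^{-t_i/2})$ for good $i$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\eta\in\Delta_i$ have top eigenvalue $e^l$, and let $\chi(X)$ be its characteristic polynomial divided by $X-e^l$. Then $\chi(\eta)$ is $\chi(e^l)$ times the spectral projection to the attracting null line, and $|\chi(e^l)|\ge(e^l-1)^n$ is bounded below. Apply it to a vector of $S_g$ close to $go$. The result spans the attracting line, has norm bounded below, and lies within $e^{-\rho/(4i)+O(t_i)}$ of $S_g$. The same applies to $\eta^{-1}$. So the basis of $W_i$ from Lemma \ref{lem:liouville} remains independent after projection to $S_g$, which gives the first assertion.

Let $i$ be good and $t=t_i$. Divide $[0,1]$ into equal intervals of length about $e^{-t/2}$. Those in which a proportion at least $c/8$ is caught have total length at least $c/8$. Since $|\cL|=e^{o(t)}$, each such interval contains points $s,s'$ caught by the same $S$ with $|s-s'|\ge e^{-3t/4}$. Their elements $\gamma,\gamma'$ are distinct, and $\eta=\gamma\gamma'^{-1}$ carries $\gamma'S$ to $\gamma S$. Hence $\eta\in\Delta_i$.

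In the ball model, the segment $[\gamma'o,\gamma o]$ lies within $O(e^{-t/2})$ of the forward endpoint of $gu_s$. By \eqref{eq:axis}, so does a point of the axis of $\eta$. Thus $gu_r(e_0+e_1)$ is within $O(e^{-t/2})$ of $W_i$ for all $r$ in the interval. Remez's inequality finishes the proof.
\end{proof}

There are good indices $i<i'$ with $W_i=W_{i'}$; call this subspace $W$. For $\eta,\eta'\in\Delta_i$ we have $\eta\eta'\eta^{-1}\in\Delta_{i'}$, so $\eta W\subset W$. Therefore $W$ is $4t_i$-special at $g$, and $\dist(g,W)\le e^{-t_{i'}/3}$. Some pair $(i,i')$ occurs with probability bounded below. For this pair put $\theta=4t_i$ and $D=t_{i'}/3$. The subspaces $W$ lie in a list of size $e^{O(\theta)}=e^{o(D)}$, so the event $\dim W<d_0$ has probability $o(1)$.
\end{proof}

\subsection{Traps force arithmeticity}

\begin{prop}\label{prop:arith}
$\Gamma_0$ is arithmetic.
\end{prop}

\begin{proof}
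Suppose not, and let $\ell_v$ be given by Theorem \ref{thm:bfms}. We construct a measure which that theorem forbids.

\emph{Step 1: an almost equivariant subspace.}
Take $\theta\prec D$ from Lemma \ref{lem:closing}. Let $K\to\infty$ so slowly that $R=(D/\theta)^{1/(K+1)}\to\infty$, and put $\theta_i=\theta R^i$ for $1\le i\le K$. For any frame $g'$, let $\cW_i(g')$ be the set of $d_0$-dimensional $W$ that are $\theta_i$-special at $g'$ and satisfy $\dist(g',W)\le e^{\theta_i-D}$.

These sets increase with $i$, and $\cW_1(g)$ is non-empty with probability bounded below. By Lemmas \ref{lem:liouville} and \ref{lem:unique}, with high probability $\cW_K(g)$ has at most one element. So for some $i<K$ we have $\cW_i(g)=\cW_{i+1}(g)$ with high probability.

Choose a scale $\rho$ with $\theta_i\prec\rho\prec\theta_{i+1}$. Let $b$ be a fixed element of $UA$, or $b=a_{-t}$ with $0\le t\le2\rho$. By \eqref{eq:dist}, $\cW_i(g)\subset\cW_{i+1}(gb)$ and $\cW_i(gb)\subset\cW_{i+1}(g)$. With \eqref{eq:inv} this gives
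\begin{equation}\label{eq:equivariant}
\cW_i(gb)=\cW_i(g)\quad\text{with high probability.}
\end{equation}
Let $W(g)$ be the element of $\cW_i(g)$ when there is exactly one, and a dummy symbol otherwise. It has entropy $O(\theta_i)=o(\rho)$.

\emph{Step 2: the measure.}
Let $W$ be a proper special subspace of dimension at least $3$. The group $\Stab_{\Gamma_0}(W)$ is non-elementary and its limit set spans $W$, so its Zariski closure contains $G_W$ \cite{CG}. The Lie algebra of this closure is defined over $\ell$ and lies between $\mathfrak{so}(W)$ and $\mathfrak{so}(W)\oplus\mathfrak{so}(W^\perp)$. Let $p_W\in\End(\mathfrak g_\ell)$ be the Killing-orthogonal projection onto it. The map $W\mapsto p_W$ is $\Gamma_0$-equivariant.

Decompose $\End(\mathfrak g_\ell)\otimes\ell_v$ into irreducible $\mathbf G$-modules. Then $p_W$ has a non-zero component in a faithful summand. For $n\ge4$, this is because $\mathbf G$ is adjoint and absolutely simple and $p_W$ is not invariant. For $n=3$, over an algebraic closure the subalgebra is a diagonal in $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. So $p_W$ has non-zero off-diagonal blocks, and these lie in copies of the faithful module $\mathfrak{sl}_2\boxtimes\mathfrak{sl}_2$.

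Fix a faithful summand $V$ in which the component of $p_{W(g)}$ is defined and non-zero with probability bounded below. Let $\varphi(g)\in\mathbb P(V)$ be its line. Restrict the law of $(g,\varphi(g))$ to this event, average it over $C$, and let $\mu\ne0$ be the limit in the compact space $\Gamma_0\backslash(G\times\mathbb P(V))$. By \eqref{eq:inv} and \eqref{eq:equivariant}, $\mu$ is $UA$-invariant. For the same reason, $(ga_{-t},\varphi(g))$ gives the same limit $\mu$ for any sequence $0\le t\le2\rho$.

\emph{Step 3: invariance under $U^-$.}
We use local entropy averages, as in \cite{HS}. At the scale $\rho$, let $Y$ consist of $Q,X_0,X_+,\bar X_-$, $W(g)$, and the element of $\Gamma_0$ (one of $O(1)$) taking $g$ to a fixed lift of its cell. Let $\chi$ be the $\mathbf e$-coordinate of $X_-$. It ranges over an interval of length $O(e^{-\rho})$, and $\Ent(\chi|Y)\ge\rho-o(\rho)$ by Lemma \ref{lem:indep}(b). Modulo $C$ and an error $O(e^{-2\rho})$ we have $g=g_Yu^-_\chi$, where $u_\chi^-=\exp(\chi\mathbf e,0,0)$ and $g_Y$ depends only on $Y$.

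Fix an integer $J\geq2$, and let $\mathcal P_l$ be the interval of the grid $J^{-2l}\Z$ containing $\chi$. For $e^{-2\rho}\le J^{-2l}\le e^{-\rho}$, the entropies $\Ent(\mathcal P_{l+1}|\mathcal P_l,Y)$ are at most $2\log J$ each and sum to at least $\rho-o(\rho)$. So one of them with $J^{-2l}\ge e^{-3\rho/2}$ equals $2\log J-o(1)$. Put $e^t=J^{2l+1}$. Modulo $C$ and an error $o(1)$,
\[ga_{-t}=g_Ya_{-t}\,u^-_{e^t\chi}.\]
By Pinsker's inequality, given $(\mathcal P_l,Y)$ and up to an average error $o(1)$, the number $e^t\chi$ is equally likely to lie in each of $J^2$ consecutive intervals of length $1/J$. Meanwhile $\varphi(g)$ depends only on $Y$. Test against a continuous $C$-invariant function, pass to the limit, and let $J\to\infty$. It follows that $\mu$ is $U^-$-invariant.

Thus $\mu$ is $H$-invariant. Its projection to $\Gamma_0\backslash G$ is dominated by Haar measure, by Theorem \ref{thm:shah}. By Moore's ergodicity theorem it is a positive multiple of Haar measure. This contradicts Theorem \ref{thm:bfms}.
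\end{proof}

\subsection{The arithmetic case}

\begin{lemma}\label{lem:specialclosed}
Let $\Gamma_0$ be arithmetic and $\theta\ge1$. If $\dim W\ge3$ and $W$ is $\theta$-special at a frame of $\K$, then $W$ is closed and $\cx(W)=O(\theta)$.
\end{lemma}

\begin{proof}
We may pass to a subgroup of finite index, replacing elements by fixed powers. Then $\Gamma_0$ preserves a lattice in a space $\mathfrak g\oplus\mathfrak k$, acting by $\Ad$ on $\mathfrak g$ and orthogonally on $\mathfrak k$. Let $G$ act on this space by $\Ad\oplus\,1$.

Let $\Delta$ be generated by the elements that make $W$ special, and let $\mathcal A$ be its linear span in $\End(\mathfrak g\oplus\mathfrak k)$. This algebra is spanned by words of bounded length in the generators. So it is represented, in an exterior power, by a non-zero integral vector $\mathbf a$ of norm $e^{O(\theta)}$. The Zariski closure of $\Delta$ in $G$ contains $G_W$, which has no non-trivial compact quotient. Hence $\mathcal A$ contains $\Ad(G_W)\oplus1$, and conjugation by $G_W$ fixes $\mathbf a$.

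Suppose $\gamma W$ meets $B_0$. By \eqref{eq:axis}, $\bH_W$ passes within $O(\theta)$ of $o$. So there is $l\in G_W$ with $d(o,\gamma lo)=O(\theta)$, and $\|\gamma\mathbf a\|=\|\gamma l\mathbf a\|\le e^{O(\theta)}$. There are only $e^{O(\theta)}$ such integral vectors.

It remains to see that $\gamma\mathbf a$ determines $\gamma W$. If $\gamma$ fixes $\mathbf a$, then $\mathcal A$ contains $\Ad(G_{\gamma W})\oplus1$. Every element of $\mathcal A$ preserves $\mathfrak{so}(W)\subset\mathfrak g$. So $G_{\gamma W}$ preserves $W$, which forces $\gamma W=W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We use the linearization argument of Dani and Margulis \cite{DM}. Take $\theta\prec D$ from Lemma \ref{lem:closing}. Let $\cW$ be the $\Gamma_0$-invariant family of closed subspaces of dimension $d_0$ whose complexity is at most a large fixed multiple of $\theta$. By Proposition \ref{prop:arith} and Lemma \ref{lem:specialclosed}, with probability bounded below,
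\begin{equation}\label{eq:deep}
\dist(y,W)\le e^{-D}\quad\text{for some }W\in\cW.
\end{equation}
By Lemmas \ref{lem:liouville} and \ref{lem:closedspecial}, the members of $\cW$ meeting $B_0$ number $e^{O(\theta)}$ and are $e^{-O(\theta)}$-separated. So by Lemma \ref{lem:unique}, with high probability at most one $W\in\cW$ has $\dist(y,W)\le e^{-D/2}$.

Fix $t\in[\sigma_1T,\sigma_2T]$, and suppose that no $W\in\cW$ satisfies $\dist(xu_sa_t,W)\le e^{-D/2}$ for all $s\in[0,1]$. Consider the finitely many maximal intervals on which this inequality holds for a given $W$. Since $\dist(xu_sa_t,W)^2$ is a polynomial in $s$ of degree at most $4$, the bound $e^{-D}$ holds for that $W$ on a proportion $O(e^{-D/4})$ of each interval. Choose a subfamily with the same union and multiplicity at most $2$. A point satisfying \eqref{eq:deep} either lies in the small part of a chosen interval or is $e^{-D/2}$-close to two members of $\cW$.

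If the supposition held for every $t$, then \eqref{eq:deep} would have probability $o(1)$. So it fails for some $t\ge\sigma_1T$ and some $W\in\cW$, and \eqref{eq:dist} gives $\dist(x,W)\le e^{-\sigma_1T}$.
\end{proof}

\section{Returns in the cover}\label{sec:returns}

For a group $\Lambda$ of isometries write $d_\Lambda(p,p')=\inf_{\gamma\in\Lambda}d(p,\gamma p')$. We apply this to frames and vectors through their base points.

\subsection{Two lemmas on slow growth}
In this subsection $m\ge2$ is fixed, $R\to\infty$, and $\Lambda$ is a sequence of groups acting freely on $\bH^m$. We assume that $\Lambda\backslash\bH^m$ has injectivity radius bounded below and that its balls of radius $2R$ have volume $e^{o(R)}$. The first lemma is a form of Varopoulos' argument \cite{Var}.

\begin{lemma}\label{lem:slow}
For every $\ep>0$ there is $c>0$ with the following property. Given $p\in\bH^m$, consider the directions at $p$ whose geodesic at time $R$ has $d_\Lambda$-distance at least $\ep R$ from $p$. The $e^{-R}$-neighborhood of this set has visual measure at most $e^{-cR}$.
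\end{lemma}

\begin{proof}
Let $\beta$ be this measure. In $\Lambda\backslash\bH^m$, let $E$ be the unit ball at $p$ and $E'$ the unit neighborhood of the endpoints in question. Put $t=R/(m-1)$. The Davies--Gaffney inequality \cite{Davies} for the heat semigroup gives
\[\langle e^{t\Delta}1_E,1_{E'}\rangle\le\sqrt{\vol E\vol E'}\;e^{-d(E,E')^2/4t}\le e^{-\ep^2R/4+o(R)}.\]
At time $t$ and distance $R+O(1)$, the heat kernel of $\bH^m$ is at least $R^{-O(1)}e^{-(m-1)R}$ \cite{DaM}. So the left side is at least $R^{-O(1)}\beta$.
\end{proof}

\begin{lemma}\label{lem:join}
Let $b,b'$ be unit vectors at points $p,p'$ with $d_\Lambda(p,p')=o(R)$. There are $e^{(m-1)R-o(R)}$ elements $\gamma\in\Lambda$ such that $[p,\gamma p']$ has length $R+o(R)$, starts at angle $o(1)$ from $b$, and ends at angle $o(1)$ from $\gamma b'$. The errors depend only on those in the hypotheses.
\end{lemma}

\begin{proof}
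We may assume $d(p,p')=o(R)$. By Lemma \ref{lem:slow}, at least half the sphere of radius $R$ about $p$ lies within $o(R)$ of $\Lambda p$. Hence $e^{(m-1)R-o(R)}$ elements $\gamma$ satisfy $d(p,\gamma p')=R+o(R)$. We correct their directions. Choose $1\prec r\prec R$ such that balls of radius $2R$ in the quotient have volume $e^{o(r)}$.

\begin{claim}
For every $q\in\bH^m$ there is $\eta\in\Lambda$ with $d(p,\eta p)\le12r$ such that $[p,\eta q]$ starts at angle $O(e^{-2r})$ from $b$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $p_t$ be the point at distance $t$ along the ray of $b$. Comparing the ball $B(p_{5r},r)$ with its image in the quotient, we find at least $e^{r/2}$ elements $\eta$ moving $p_{5r}$ by at most $2r$. If the Gromov product $(\eta q|p_{5r})_p$ is at least $2r$, we are done. Otherwise, since $(\eta p_{5r}|p_{5r})_p\ge3r$, the segment $[\eta p_{5r},\eta q]$ passes within $O(1)$ of $p_{2r}$. Then $\eta^{-1}p_{2r}$ lies within $O(1)$ of the segment $[p_{5r},q]$ and within $5r$ of $p_{5r}$. Only $O(r)$ elements $\eta$ can do this.
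\end{proof}

Given $\gamma$, apply the claim with $q=\gamma p'$ to get $\eta$. Apply it again to the vector $-b'$ at $p'$, with $q=(\eta\gamma)^{-1}p$, to get $\eta'$. Then $\eta\gamma\eta'^{-1}$ is as required, because the second correction moves the far endpoint by only $O(r)=o(R)$. The map $\gamma\mapsto\eta\gamma\eta'^{-1}$ is at most $e^{O(r)}$ to one.
\end{proof}

\subsection{Filling windows}
We return to the frame $x$ and the random frame $y$.

\begin{definition}
Let $W$ be a sequence of closed subspaces of dimension $m+1$ with $\cx W=o(T)$. The window $[\sigma_1,\sigma_2]$ \emph{fills} $W$ if its entropy is at least $m-1$ and $\dist(x,W)\le e^{-\sigma T}$ for some constant $\sigma>\sigma_2$.
\end{definition}

Suppose the window fills $W$. Let $W'\supset W$ be closed with $\cx W'=o(T)$, and let $\Lambda=\Stab_\Gamma(W)\cap\Stab_\Gamma(W')$. By Lemma \ref{lem:growth}, for every sufficiently large scale $\rho$, balls of radius $\sigma T$ in $\Lambda\backslash\bH_W$ have volume $e^{o(\rho)}$. Fix such a scale and put $\delta=e^{-\rho}$.

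Choose $x'$ within $O(e^{-\sigma T})$ of $x$ with $x'P_2\subset W$. The frame $x'u_sa_t$ is within $O(e^{t-\sigma T})$ of $xu_sa_t$. For $t\le\sigma_2T+O(\rho)$ this is far smaller than $\delta$, so we may replace $x$ by $x'$ in the definition of $y$. Modulo $\Lambda$ and $C$, the frame $y$ now lies in one of $e^{o(\rho)}$ charts as in \S\ref{ss:lines}, with $g_0P_m=W$ and $w,v,z\in\R^{m-1}$. Define $\omega,\xi,v,z$ using these charts, with $\xi$ seen from $g_0o$.

Given the chart, these variables are equivalent to the ones of \S\ref{ss:lines}, and the chart has entropy $o(\rho)$. So \eqref{eq:chart} gives
\begin{equation}\label{eq:full}
\Ent(\xi\mid\text{chart})\ge(m-1)\rho-o(\rho),\qquad \Ent(v,z\mid\omega)\ge2(m-1)\rho-o(\rho).
\end{equation}
Both bounds are as large as possible, so \ref{E2} applies.

\begin{lemma}\label{lem:drift}
With $s$ uniform in $[0,1]$, we have $\E\,d_\Lambda(xu_sa_t,xu_sa_{t'})=o(T)$, uniformly for $t,t'\in[\sigma_1T,\sigma_2T]$.
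\end{lemma}

\begin{proof}
By \eqref{eq:full}, with high probability $\xi$ avoids the directions of Lemma \ref{lem:slow} with $R=\rho$, for each fixed $\ep$. Thus $\E\,d_\Lambda(y,ya_\rho)=o(\rho)$. Now take expectations in
\[d_\Lambda(xu_sa_t,xu_sa_{t'})\le2\rho+\frac1\rho\int_{\sigma_1T}^{\sigma_2T}d_\Lambda(xu_sa_r,xu_sa_{r+\rho})\,dr.\qedhere\]
\end{proof}

\begin{prop}\label{prop:return}
Suppose the window fills $W$ and $\E\,d_\Lambda(x,y)=o(T)$, where $\Lambda=\Stab_\Gamma(W)$. Let $b\in\T^1\bH_W$ be based at bounded distance from $o$, and fix $\ep>0$. Then some frame of $xUA$ lies over a vector within $\ep$ of $\Lambda b$.
\end{prop}

\begin{proof}
Take the scale $\rho$ so large that also $\E\,d_\Lambda(x,y)=o(\rho)$. Given $\omega$, which records $g_0$ and the rounded $w$, let $\Omega$ be the set of $z'\in\R^{m-1}$ with $|z'|\le10$ such that $g_0n^-(w)n(z')a_t$ lies over a vector within $\ep/2$ of $\Lambda b$ for some $0\le t\le3\rho/4$. For a function $f$ on $\R^{m-1}$ put
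\[\mathcal Rf(z,v)=\int_0^1f(z+sv)\,ds .\]
Suppose the proposition fails. Errors of size $O(\delta)$ are still $o(1)$ at time $3\rho/4$. So by \eqref{eq:line}, $\mathcal R1_\Omega$ vanishes on the $\delta$-cube of $(z,v)$.

Let $\delta'=e^{-\rho/4}$. Take a smooth compactly supported probability density that is positive on the closed unit ball, and let $\psi$ be its rescaling to size $\delta'$.

\begin{claim}
With high probability, $\mathcal R(1_\Omega*\psi)\ge e^{-o(\rho)}$ on the $\delta$-cube of $(z,v)$.
\end{claim}

\begin{proof}[Proof of the claim]
By \eqref{eq:inv}, with high probability $d_\Lambda(x,yu_sa_{\rho/4})=o(\rho)$ for at least half of the $s\in[0,1]$. For such $s$, apply Lemma \ref{lem:join} with $R=\rho/3$ to the vector under $g_0n^-(w)n(z+sv)a_{\rho/4}$ and to $b$.

For each resulting $\gamma$, consider the $z'$ whose geodesic passes within a small fixed multiple of $\ep$ of the base point of $\gamma b$. They lie within $\delta'$ of $z+sv$, belong to $\Omega$, and have measure $e^{-(m-1)(\rho/4+\rho/3)+o(\rho)}$. Each $z'$ arises from $O(\rho)$ elements $\gamma$. Summing over $\gamma$ gives $1_\Omega*\psi(z+sv)\ge e^{-o(\rho)}$. Since $1_\Omega*\psi$ is $O(1/\delta')$-Lipschitz, the bound persists on the cube.
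\end{proof}

We finish with Kaufman's $L^2$ argument for projections \cite{Kaufman}. For a frequency $\eta\in\R^{m-1}$,
\[\int_{|v|\le3}\Big|\int_0^1e^{is\eta\cdot v}ds\Big|^2dv=O(1/|\eta|),\qquad|1-\hat\psi(\eta)|^2=O(\delta'|\eta|).\]
By Plancherel's theorem in $z$,
\[\int_{|v|\le3}\int\big|\mathcal R1_\Omega-\mathcal R(1_\Omega*\psi)\big|^2\,dz\,dv=O(\delta').\]
So, given $\omega$, there are at most $e^{(2(m-1)-1/4+o(1))\rho}$ cubes of side $\delta$ on which the first function vanishes and the second is at least $e^{-o(\rho)}$. With high probability $(z,v)$ lies in one of them. This contradicts \eqref{eq:full} and \ref{E2}.
\end{proof}

\section{Structure of orbit closures}\label{sec:structure}

We now allow $n\ge2$. Since $\Gamma_0$ has exponential growth, $\Gamma$ is a non-trivial normal subgroup, and its limit set is the whole sphere.

\subsection{Generic planes}

\begin{prop}\label{prop:generic}
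If $2\le k\le n$ and $gP_k$ is generic, then $gB_k$ projects to a dense subset of $\T^1M$.
\end{prop}

\begin{proof}
We use downward induction on $k$. For $k=n$ the projection consists of all vectors with a given backward endpoint, and $\Gamma$ acts minimally on the sphere. Let $k<n$, and let $Z\subset\T^1M$ be the closure of the projection. It suffices to find a generic $W_\infty$ of dimension $m+1>k+1$ such that $Z$ contains the image of $\T^1\bH_{W_\infty}$. After a deck transformation we may assume $g\in\K$.

\emph{Step 1: choosing a $2$-plane.}
Let $r\in\SO(k-1)$ be a random rotation of $\langle e_2,\dots,e_k\rangle$. For each $W$, the probability that $\dist(gr,W)<\ep\dist_k(g,W)$ is $O(\ep)$. By Lemma \ref{lem:closedspecial}, at most $e^{O(1+\theta)}$ closed subspaces of complexity at most $\theta$ meet $B_0$. So by the Borel--Cantelli lemma we can fix $x=gr$ with
\begin{equation}\label{eq:dioph}
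\dist_k(g,W)\le e^{O(1+\cx W)}\dist(x,W)
\end{equation}
for all closed $W$ meeting $B_0$. In particular $xP_2$ is generic. Also $xUA\subset gB_kr$ projects into $Z$.

\emph{Step 2: choosing the times.}
Given $T\to\infty$ and $\sigma>0$, call a sequence $W$ of closed subspaces \emph{$\sigma$-near} if $\cx W=o(T)$ and $\dist(x,W)\le e^{-\sigma T}$. By \eqref{eq:dioph}, $gP_k$ is then within $e^{-\sigma T+o(T)}$ of $W$. Together with Lemmas \ref{lem:liouville} and \ref{lem:closedspecial}, this shows:
\begin{itemize}
\item[$(*)$] a near sequence has dimension at least $k+1$, and one of dimension $k+1$ is contained in every other near sequence.
\end{itemize}

If some choice of $T$ admits a near sequence $W^0$ of dimension $k+1$, replace $T$ by $-\log\dist(x,W^0)$ and put $\sigma_0=1$. The new $T$ is finite because $xP_2$ is generic, and still $\cx W^0=o(T)$. Otherwise take any $T$ and put $\sigma_0=0$. In both cases, by $(*)$, no sequence of dimension $k+1$ is $\sigma$-near with $\sigma>\sigma_0$.

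Let $W$ have the least dimension, $m+1$, among sequences that are $\sigma$-near for some $\sigma>\sigma_0$, and fix such a $\sigma$. The whole space is a candidate, and $m>k$. By Theorem \ref{thm:entropy}, every window in $(\sigma_0,\sigma)$ fills $W$. If $\sigma_0=1$, the same theorem and $(*)$ show that every window in $(0,1)$ fills $W^0$, and that $W^0\subset W$.

\emph{Step 3: returning.}
Let $\Lambda=\Stab_\Gamma(W)$ and fix a window in $(\sigma_0,\sigma)$, with random frame $y$. Apply Lemma \ref{lem:drift} to the pair $W^0\subset W$ on windows in $(0,\sigma_0)$, and to the pair $W\subset W$ on windows in $(\sigma_0,\sigma)$. In both cases the group in that lemma is contained in $\Lambda$. Two windows cover all but an arbitrarily small part of $(0,\sigma)$, and geodesics have unit speed. Hence $\E\,d_\Lambda(x,y)=o(T)$.

Let $W_\infty=\lim W$. It contains $xP_2$, so it is Lorentzian and generic. Every vector of $\T^1\bH_{W_\infty}$ is a limit of vectors $b\in\T^1\bH_W$. By Proposition \ref{prop:return} its image lies in $Z$.
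\end{proof}

\subsection{Frames}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x=\Gamma g$, and let $W$ be the smallest closed subspace containing $gP_k$, say of dimension $m+1$. Multiplying $g$ by an element of $\SO(n-k)$, which commutes with $H_k$, we may assume $gP_m=W$. Put $\Lambda_0=\Stab_{\Gamma_0}(W)$ and $\Lambda=\Gamma\cap\Lambda_0$.

Let $L'$ be the identity component of the closure of the group $\Lambda G_W$. Since $\Stab_G(W)/G_W$ is compact, $L'$ is the product of $G_W$ with a compact connected subgroup of $\SO(W^\perp)$, and this closure equals $\Lambda L'$. The group $\Lambda_1=\Lambda\cap L'$ is normal in $\Lambda_0$ and has finite index in $\Lambda$, and $\Lambda_1G_W$ is dense in $L'$. The translates of $\bH_W$ are locally finite, so $\Gamma L'$ is closed. Thus $xL$ is closed for $L=g^{-1}L'g\supset H_k$. It remains to show that the closure $X$ of $\Lambda_1gB_k$ in $\mathcal F=\Lambda_1\backslash L'g$ is all of $\mathcal F$.

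Up to index two, $\Lambda_0$ acts on $\bH_W$ as a torsion-free uniform lattice of $G_W$, for which $gP_k$ is generic. The group $\Lambda_0/\Lambda_1$ maps to $\Gamma_0/\Gamma$ with finite kernel, so it has subexponential growth. By Proposition \ref{prop:generic}, $X$ projects onto $\Lambda_1\backslash\T^1\bH_W$. The fibers of this projection are orbits of a compact group commuting with $A$. So if some $A$-orbit is dense in $\mathcal F$, then so is an $A$-orbit contained in $X$, and $X=\mathcal F$.

By Baire's theorem, it is now enough to show that every non-empty open $A$-invariant set $O\subset\mathcal F$ is dense. The limit set of $\Lambda_1$ is $\partial\bH_W$, so the frames over closed geodesics are dense in $O$. Such a frame $y$ is recurrent in both time directions. If $u$ lies in $N\cap H_m$ or $N^-\cap H_m$, then $yu$ is asymptotic to $y$ in one of these directions, and so $yu\in O$. Hence $\overline O$ is invariant under these two groups, which generate $H_m$. Every $H_m$-orbit in $\mathcal F$ is dense, because $\Lambda_1G_W$ is dense in $L'$. So $\overline O=\mathcal F$.

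Finally, the closure of the plane in $M$ is the image of $\bH_W$. So its closure in $M_0$ is the compact image of $\bH_W$, which has dimension $m$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:planes} and \ref{cor:height}]
We have just seen that the closures of the plane in $M$ and in $M_0$ are the images of $\bH_W$, and that $\Lambda\backslash\bH_W\to M$ is proper. Either image is everything exactly when $W=\R^{n,1}$.

In a $\Z$-cover, $\Lambda_0/\Lambda$ is a subgroup of $\Z$. If it is trivial, then $\Lambda\backslash\bH_W$ is compact. Otherwise $\tau$ is unbounded above and below on the image of $\bH_W$, and hence on the connected plane that is dense in it.
\end{proof}

\end{document}
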